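\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openquestion}{Open question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathbf{S}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\scj}{sc}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\nc}{nc}
\DeclareMathOperator{\dc}{dc}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\Res}{Res}

\title{Corner magnetization of the Ising model in a wedge}
\author{Claude}
\date{Autonomous unpublished manuscript}

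\begin{document}
\maketitle

\begin{abstract}
We determine the spontaneous magnetization at the tip of a wedge with free sides for the Ising model on the square and triangular lattices, with arbitrary ferromagnetic couplings and at every temperature below the critical one. The sides may follow any two lattice lines, or diagonals of the square lattice, so re-entrant corners, slits and angles beyond $2\pi$ are included. As in Budd's treatment of lattice walks by winding angle, in an elliptic coordinate the passage through an angular sector is one of a commuting family of diagonal operators, which allows the repeated reflections between the two sides to be summed.

Two applications follow. We prove the predicted corner exponent $\pi/(2\theta)$ for these wedges and compute the amplitude. We also show that on the isotropic square lattice the magnetization at a corner of $M$ right angles is an algebraic function of the Boltzmann weight exactly when $M$ is not a multiple of four.
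\end{abstract}

\section{Introduction}

The spontaneous magnetization of the planar Ising model depends on where it is measured. In the bulk it is given by the Onsager--Yang formula \cite{Yang} and vanishes like $(T_c-T)^{1/8}$. On a straight free boundary it was computed by McCoy and Wu \cite{MW}, and the exponent is $1/2$. At the tip of a wedge of opening angle $\theta$ the exponent was predicted to be $\pi/(2\theta)$ by Cardy \cite{Cardy} and by Barber, Peschel and Pearce \cite{BPP}.

The problem of computing the corner magnetization itself goes back to \cite{BPP} and is reviewed in \cite{IPT}. For the quadrant of the square lattice with couplings $J_1,J_2$, Kaiser and Peschel \cite{KP} conjectured the value
\begin{equation}\label{eq:KP}
1-\tfrac12(\coth J_1-1)(\coth J_2-1),
\end{equation}
and Abraham and Latr\'emoli\`ere \cite{AL} proved it. Davies and Peschel \cite{DP} then obtained formulas for corners of the square lattice from functional equations for corner transfer matrices and vertex operators, by an argument that is not rigorous. To our knowledge the half-plane and the quadrant are the only wedges for which a formula has been proved. Conformal invariance \cite{CHI} holds in general domains, but it concerns the scaling limit and gives no value at a fixed temperature.

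Here we solve the problem for all wedges bounded by lattice lines. One step of the proof resembles Budd's enumeration of walks by winding angle \cite{Budd}. There the plane is cut into sectors, each sector is encoded in an operator on Dirichlet space, and an elliptic change of variable diagonalizes all these operators at once, with eigenvalues given by powers of the nome. The opening angle then enters only as an exponent, and non-convex cones are no harder than convex ones. Operators with the same spectrum appear in our analysis of the order--disorder observable of the Ising model. We begin with the definitions.

Consider the square lattice ($d=2$) or the triangular lattice ($d=3$), with coupling $J_i>0$ on the edges of the $i$th direction, $1\le i\le d$. The inverse temperature is included in the $J_i$. We assume throughout that $T<T_c$, which means that $\sum_i\arctan\sinh 2J_i>\pi/2$. Jacobi elliptic functions of modulus $k$ are written with an angle as argument,
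\[
\sn\phi=\sn(K\phi/\pi,k),\qquad \eps=K/K',\qquad \tau=2\pi/\eps ,
\]
where $K,K'$ are the complete elliptic integrals. There are a unique $k\in(0,1)$ and unique angles $\phi_i\in(0,\pi)$ such that
\begin{equation}\label{eq:param}
\sinh 2J_i=\scj\phi_i,\qquad \phi_1+\dots+\phi_d=\pi
\end{equation}
(see Appendix \ref{sec:app}). We draw the lattice so that each edge of the $i$th direction is a diagonal of a unit rhombus with angle $\phi_i$ at the endpoints of the edge. For equal couplings this is the usual picture.

Take two half-lines from a vertex $o$, with directions $\psi_-<\psi_+$. Each must run along edges or, on the square lattice, along a diagonal. The \emph{wedge} $\Omega$ is the graph of all vertices and edges in the closed sector between them, and $\theta=\psi_+-\psi_-$ is its \emph{angle}. For $\theta\ge2\pi$ the sector is taken in the cover of the plane branched at $o$. To each side we attach the number
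\[
\eta_\pm=\begin{cases}(\pi-\phi_i)/2&\text{if it runs along edges of the $i$th direction,}\\ \pi/2&\text{if it runs along a diagonal.}\end{cases}
\]
Let $\langle\cdot\rangle$ be the plus state on $\Omega$. It is the limit of the Ising measures in which the spins outside a large ball are frozen to $+1$, the sides being free. The \emph{corner magnetization} is $m=\langle\sigma_o\rangle$.

\paragraph{Main result}
The corner magnetization depends on the lattice only through $\eps$, $\theta$ and $\eta_\pm$.

\begin{theorem}\label{thm:main}
For every wedge and every $T<T_c$,
\begin{equation}\label{eq:main}
m=\exp\Bigg(-\sum_{n\ge1\text{ odd}}\frac2n\,\frac{\cosh(n\eps\eta_-/2)\,\cosh(n\eps\eta_+/2)}{\sinh(n\eps\theta/2)\,\cosh(n\eps\pi/2)}\Bigg).
\end{equation}
Equivalently $m=F(\eta_-+\eta_+)F(\eta_--\eta_+)$, where
\begin{equation}\label{eq:F}
F(x)=\prod_{j,l\ge0}\ \prod_{\pm}\Big[\tanh\frac{\eps}{4}\big((2j+1)\theta+(2l+1)\pi\pm x\big)\Big]^{(-1)^l}.
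\end{equation}
\end{theorem}

As an example, take the square lattice with $J_1=J_2=J$ and a wedge made of $M$ quadrants. With $b=e^{-\eps\pi/4}$ the formula reads
\begin{equation}\label{eq:iso}
m=\exp\Big(-\sum_{n\text{ odd}}\frac2nP_M(b^n)\Big),\qquad P_M(b)=\frac{b^{M+1}(1+b)^2}{(1-b^{2M})(1+b^4)} .
\end{equation}
In terms of $a=e^{-2J}$ one has $b=a+a^3+\cdots$. For $M=1$ we find $m=1-2a^2-4a^3-6a^4-\cdots$, in agreement with \eqref{eq:KP}. For the re-entrant corner, $M=3$, we find $m=1-2a^4-4a^5-10a^6-\cdots$, which agrees with a direct count of the smallest clusters of minus spins at the tip.

\paragraph{Application: Critical behaviour}
In Corollary \ref{cor:crit} we show that $m\sim\mathrm{const}\cdot(T_c-T)^{\pi/(2\theta_c)}$ with an explicit constant, where $\theta_c$ is the angle of the wedge in the critical embedding. On the isotropic square lattice the angles $45^\circ$, $135^\circ$, $270^\circ$ and $360^\circ$ thus have exponents $2$, $2/3$, $1/3$ and $1/4$. On the isotropic triangular lattice the angles $60^\circ$ and $120^\circ$ have exponents $3/2$ and $3/4$. With unequal couplings the exponent in general varies continuously.

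\paragraph{Application: Algebraicity}
The magnetizations in the bulk, on a straight boundary and in the quadrant are all algebraic functions of $e^{-2J}$. Corollary \ref{cor:alg} shows that \eqref{eq:iso} is algebraic precisely when $4\nmid M$. In particular the magnetization at the tip of a slit is transcendental.

\paragraph{Discussion}
Several ingredients are classical. The observable is that of Kadanoff and Ceva \cite{KC}, its quadratic primitive is due to Smirnov \cite{Smirnov}, and the elliptic plane waves are those of the $Z$-invariant model \cite{Baxter,BdTR}. Superposing plane waves with an amplitude that obeys one reflection equation for each side is the method of Malyuzhinets \cite{Mal} in diffraction theory. The symmetries in Lemma \ref{lem:sym} are functional equations of the kind used in \cite{JMN,DP}. There they are argued heuristically and solved under analyticity assumptions. Here both the equations and the analyticity are read off from an explicit integral.

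\begin{openquestion}
Is there a formula for sides of other rational slopes? The reflection equations then no longer appear to be scalar.
\end{openquestion}

\section{The magnetization at the tip}

We compare two solutions of one linear equation in the wedge. The first is the Ising observable $U$, whose value at the tip is $m$. The second is an explicit solution $V$ built with the sector operators. A conservation law will give $mN=1$, where $N$ is the sum of two values of $V$ at the tip, and we then evaluate $N$. Below, $C$ and $\kappa$ denote positive constants that may depend on the wedge and the couplings.

\subsection{The propagation equation}

The rhombi of the edges of $\Omega$ tile a surface. We call the vertices of $\Omega$ \emph{primal}, the other vertices of the rhombi \emph{dual}, and the sides of the rhombi \emph{links}. Put $\xi_\pm=\pi/2-\eta_\pm\in[0,\pi/2)$ and
\[
\alpha_-=\psi_--\xi_-,\quad\beta_-=\psi_-+\xi_-,\qquad\alpha_+=\psi_++\xi_+,\quad\beta_+=\psi_+-\xi_+ .
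\]
The surface is bounded by two paths of links $\partial_\pm$ that start at $o$. The steps of $\partial_\pm$ have alternately the directions $\alpha_\pm$ and $\beta_\pm$.

A link has a direction $\alpha$, measured from its primal endpoint $v$ and defined modulo $2\pi$. A \emph{spinor} assigns to each link and each real representative $\alpha$ a number $X(v,\alpha)$ that changes sign under $\alpha\to\alpha+2\pi$. At the tip we label the links by $\alpha\in[\alpha_-,\alpha_+]$.

Consider a rhombus with primal vertices $v,v'$, whose links at $v$ have directions $\alpha$ and $\beta=\alpha+\phi$ with $0<\phi<\pi$. A spinor is a \emph{solution} if for every such rhombus
\begin{equation}\label{eq:P}
\begin{pmatrix}X(v,\alpha)\\X(v',\alpha-\pi)\end{pmatrix}=
\begin{pmatrix}\cn\phi&\sn\phi\\-\sn\phi&\cn\phi\end{pmatrix}
\begin{pmatrix}X(v,\beta)\\X(v',\beta-\pi)\end{pmatrix}.
\end{equation}
The second row is the first with $v$ and $v'$ exchanged. A solution is \emph{free} if at all primal vertices $v\neq o$ of the two sides
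\begin{equation}\label{eq:bc}
X(v,\alpha_-)=X(v,\beta_--\pi)\ \text{ on }\partial_-,\qquad X(v,\alpha_+)=X(v,\beta_++\pi)\ \text{ on }\partial_+ .
\end{equation}

The matrix in \eqref{eq:P} is orthogonal. Hence for two solutions $X,Y$ there is a function $H_{X,Y}$ on the primal and dual vertices, unique up to a constant, such that
\begin{equation}\label{eq:H}
H_{X,Y}(v)-H_{X,Y}(f)=X(c)Y(c)
\end{equation}
for every link $c$ from a primal vertex $v$ to a dual vertex $f$. If both solutions are free, then $H_{X,Y}$ is constant on the dual vertices of $\partial_-$, and also on those of $\partial_+$.

Let $E(\phi)=i\sqrt{k'}\scj\phi$, so that $E(\phi)E(\phi+\pi)=1$. For a primal or dual vertex $x$, let $e_x(\omega)$ be the product of $E(\omega-\gamma)$ over the directions $\gamma$ of the steps of a path of links from $o$ to $x$. It does not depend on the path. The \emph{plane wave} with parameter $\omega\in\C$ is
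\[
X_\omega(v,\alpha)=e_v(\omega)\nc(\omega-\alpha).
\]
It is a solution. Indeed, with $x=\omega-\alpha$ and $y=\omega-\beta$, the first row of \eqref{eq:P} multiplied by $\cn x\cn y/e_v$ is the addition formula \eqref{eq:add}. Note that $X_{\omega+i\tau}=-X_\omega$.

One plane wave is special. Set
\[
\omega_*=\psi_-+\frac\pi2+\frac{i\tau}2,\qquad Z=-i\dn(\pi-\eta_-)\,X_{\omega_*}.
\]
By \eqref{eq:shift}, $Z$ is real and invariant under the translation $\mathsf t=e^{i\alpha_-}+e^{i\beta_-}$ along $\partial_-$. On $\partial_-$ it takes the values
\begin{equation}\label{eq:Zval}
Z(v,\alpha_-)=Z(v,\beta_--\pi)=k\cd\eta_- .
\end{equation}

To estimate plane waves we need three properties of shortest paths. Every link $c$ is the last step of a shortest path from $o$. We write $|c|$ for its length and call its step directions, measured continuously across the wedge, the \emph{directions of $c$}.
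\begin{enumerate}
\item[(G1)] The directions of $c$ lie in $[\alpha_-,\alpha_+]$ and span an interval shorter than $\pi$.
\item[(G2)] The only possible direction in $[\alpha_-,\psi_-]$ is $\alpha_-$. All steps in this direction, except at most one, can be grouped into disjoint pairs of steps $(\alpha_-,\beta_-)$. The mirror statement holds for $\partial_+$.
\item[(G3)] The four links of a rhombus lie on shortest paths to one of its vertices.
\end{enumerate}
These are seen by inspection. On the square lattice the links form a copy of $\Z^2$, a shortest path uses two consecutive directions, and a side is a coordinate axis or the staircase along a diagonal of this $\Z^2$. On the triangular lattice the primal vertices between two consecutive lattice lines are the points $j(e^{i\gamma_0}+e^{i\gamma_1})+l(e^{i\gamma_1}+e^{i\gamma_2})$ with $j,l\ge0$, for three consecutive directions $\gamma_0,\gamma_1,\gamma_2$.

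By (G1) there is a number $\varphi\in(\psi_-,\psi_+)$ at distance less than $\pi/2$ from all directions of $c$. We call it \emph{admissible} for $c$. A finite set of values of $\varphi$ suffices for all links.

\begin{lemma}\label{lem:decay}
Let $\varphi$ be admissible for $c$.
\begin{enumerate}
\item[(i)] $|X_\omega(c)|\le Ce^{-\kappa|c|}$ on the line $\re\omega=\varphi$.
\item[(ii)] The same bound holds at $\omega=\chi+i\tau/2$ if $\varphi<\chi<\psi_-+\frac\pi2$ or $\psi_+-\frac\pi2<\chi<\varphi$.
\item[(iii)] If $\varphi<\psi_-+\frac\pi2$, then $|Z(c)|\le Ce^{-\kappa\dist(c,\partial_-)}$. If in addition $\alpha_-$ is not a direction of $c$, then $|Z(c)|\le Ce^{-\kappa|c|}$.
\end{enumerate}
The constants may depend on $\varphi$ and $\chi$.
\end{lemma}

\begin{proof}
Up to a constant, $X_\omega(c)$ is a product of factors $E(\omega-\gamma)$, one for each step but the last, and a factor $\nc(\omega-\gamma)$ or $\dc(\omega-\gamma)$ for the last step. Since $|E(\phi)|<1$ for $|\re\phi|<\pi/2$, we get (i).

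The function $\ell(\phi)=\log|E(\phi+i\tau/2)|=\log(\sqrt{k'}/\dn\phi)$ is even, increases on $[0,\pi]$ and satisfies $\ell(\pi-\phi)=-\ell(\phi)$. Let $\varphi<\chi\le\psi_-+\pi/2$ and put $w=\chi-\psi_-$. A step with $\gamma>\psi_-$ has $|\chi-\gamma|<\pi/2$, so $\ell(\chi-\gamma)<0$. By (G2) the remaining steps, except at most one, occur in pairs. Each pair contributes $\ell(w+\xi_-)+\ell(w-\xi_-)$, which is negative for $w<\pi/2$ and zero for $w=\pi/2$. This proves the first case of (ii), and the second is its mirror image. It also proves (iii), because $\dist(c,\partial_-)$ is at most a constant plus the number of unpaired steps.
\end{proof}

Let $\mathbb H$ be the half-plane whose boundary contains $\partial_-$. Fix a path of links $\Gamma$ in $\mathbb H$ that starts at a dual vertex of the boundary and stays within bounded distance of a half-line of direction slightly larger than $\psi_-$. The \emph{flux} $\Phi(X,Y)$ is the total increment of $H_{X,Y}$ along $\Gamma$.

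\begin{lemma}\label{lem:half}
We have $\Phi(Z,Z)=1$. Every $\mathsf t$-invariant solution in $\mathbb H$ that satisfies the first condition in \eqref{eq:bc} is a multiple of $Z$.
\end{lemma}

\begin{proof}
Since $\nc^2=1-E^2/k'$, the function equal to $e_v^2$ at primal vertices and to $e_f^2/k'$ at dual vertices satisfies \eqref{eq:H} for $X=Y=X_\omega$. For $Z$ it must be multiplied by $-\dn^2(\pi-\eta_-)$. The result equals $-1$ at the dual vertices of the boundary and tends to $0$ along $\Gamma$, by the proof of Lemma \ref{lem:decay}(iii).

For the second claim, subtract a multiple of $Z$ to obtain a solution $W$ that vanishes on the boundary links. The half-plane is a stack of layers. Each layer rests on a periodic path whose primal-to-dual and dual-to-primal steps have directions $\alpha$ and $\beta$, with $\{\alpha,\beta\}=\{\alpha_-,\beta_-\}$. Suppose that $W$ vanishes on this path. By \eqref{eq:P}, if $W$ vanishes on two adjacent links of a rhombus, then it vanishes on all four. This settles the layers that consist of rhombi with two links on the path.

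Any other layer is a strip of rhombi whose transversal links are all parallel to one direction $\nu\in(\beta_-,\alpha_-+\pi)$. Two applications of \eqref{eq:P} give, for primal $v$ on the path,
\[
W(v+\mathsf t,\nu)=-\cs(\nu-\alpha)\scj(\beta+\pi-\nu)\,W(v,\nu).
\]
The factor is negative, so invariance forces $W(v,\nu)=0$. Hence $W$ vanishes on this layer too.
\end{proof}

\subsection{The Ising observable}

We recall the observable of \cite{KC}; see \cite{CCK} for a full account. Freeze the spins outside a large ball and merge them into one vertex $g$. This gives a finite planar graph whose outer face contains the dual vertices of $\partial_\pm$. For a link from $v$ to $f$, choose a set $D$ of edges whose duals form a path from $f$ to the outer face, and consider
\[
\pm\langle\sigma_v\mu_D\rangle,\qquad \mu_D=\prod_{xx'\in D}e^{-2J_{xx'}\sigma_x\sigma_{x'}} .
\]
The sign is fixed by continuation from the link $(o,\alpha_-)$, where $D=\emptyset$ and the sign is $+$. We pass between adjacent links of the rhombus of an edge $e$ and let the direction vary continuously. If the two links share their primal vertex, we replace $D$ by $D\triangle\{e\}$. If they share their dual vertex, we keep $D$ and change the sign when $e\in D$.

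The result is a spinor. It satisfies \eqref{eq:P}, because $e^{-2J\sigma\sigma'}=\cosh2J-\sigma\sigma'\sinh2J$ and, by \eqref{eq:param}, $\cn\phi=1/\cosh2J$ and $\sn\phi=\tanh2J$. We denote its infinite-volume limit by $U$.

\begin{proposition}\label{prop:U}
$U$ is a bounded free solution with $U(o,\alpha_-)=-U(o,\alpha_+)=m$. As $j\to\infty$ the translates $U(\cdot+j\mathsf t)$ converge pointwise to $Z$.
\end{proposition}

\begin{proof}
If $D$ is the set of all edges at a vertex $v$, then flipping $\sigma_v$ gives $\langle\sigma_v\mu_D\rangle=-\langle\sigma_v\rangle$. Following the sign rule along the boundary therefore gives $U(v,\alpha_\mp)=\pm\langle\sigma_v\rangle$ on $\partial_\mp$, together with \eqref{eq:bc}.

Next, $|\langle\sigma_v\mu_D\rangle|\le\langle\mu_D\rangle$. By Kramers--Wannier duality the right-hand side is the magnetization at $f$ in the dual model, with the spin of the outer face fixed to $+1$. The dual model is above its critical temperature. In such a model the magnetization at the centre of a ball of radius $n$ with plus boundary is at most $Ce^{-\kappa n}$ \cite[Theorem 1.2]{DRT}. Griffiths' inequalities then give, uniformly in the volume,
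\begin{equation}\label{eq:Udecay}
|U(c)|\le Ce^{-\kappa\dist(c,\partial_-\cup\partial_+)} .
\end{equation}

We claim that $\langle\prod_{x\in A}\sigma_{x+j\mathsf t}\rangle$ converges for every finite set $A$ of vertices of $\mathbb H$. If $\theta\le\pi$, then $\Omega+\mathsf t\subset\Omega$, and the sequence increases by Griffiths' inequalities. If $\theta>\pi$, then $\Omega$ contains $\mathbb H$, so the sequence is bounded below by the correlation in the plus state of $\mathbb H$. It is bounded above by the correlation in any fixed half-ball with plus boundary once $j$ is large, so it converges to that lower bound.

Each value of $U$ is the expectation of a local function. Hence the translates of $U$ converge to a $\mathsf t$-invariant solution. By Lemma \ref{lem:half} and \eqref{eq:Zval} this limit is $\lambda Z$ for some $\lambda\ge0$.

To find $\lambda$, return to the finite graph. The observable has modulus $1$ on a link from $g$ to the outer face. So $H_{U,U}$ increases by exactly $1$ along $\Gamma+j\mathsf t$, followed until it first meets a frozen vertex. By \eqref{eq:Udecay} the increments decay exponentially along this path, uniformly in the volume and in $j$. Letting first the volume and then $j$ tend to infinity gives $\Phi(\lambda Z,\lambda Z)=1$. Thus $\lambda=1$.
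\end{proof}

\subsection{The sector operators}

A plane wave depends on directions only through their differences with $\omega$. In a superposition $\oint X_\omega\,s(\omega)\,d\omega$, turning through a sector of angle $\theta$ therefore acts on $s$ as a translation by $\theta$. Such translations are diagonal in the variable $e^{-\eps\omega}$.

Let $\mathcal D$ be the Dirichlet space of analytic functions $f=\sum_{n\ge1}f_n\zeta^n$ on the unit disc with $\sum n|f_n|^2<\infty$. For $\theta>0$ define
\[
(\op_\theta f)(\zeta)=f(e^{-\eps\theta}\zeta).
\]
These operators are compact and self-adjoint, satisfy $\op_\theta\op_{\theta'}=\op_{\theta+\theta'}$, and have the eigenvalues $e^{-n\eps\theta}$. They are the first-passage operators $\mathbf J^{(\theta,-\infty)}$ of \cite{Budd} written in their eigenbasis, with nome $e^{-\eps\pi}$. We attach a coordinate to each side,
\[
w=\omega-\psi_-,\quad w'=\psi_+-\omega,\qquad z=e^{\eps w},\quad z'=e^{\eps w'} .
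\]

\begin{lemma}\label{lem:op}
For $f_\pm\in\mathcal D$ put $g_\pm=(1-\op_{2\theta})^{-1}(f_\pm+\op_\theta f_\mp)$ and $h=g_-(1/z)+g_+(1/z')$. Then $h-f_-(1/z)$ is even in $w$, and $h-f_+(1/z')$ is even in $w'$.
\end{lemma}

\begin{proof}
We have $g_-=f_-+\op_\theta g_+$ and $1/z'=e^{-\eps\theta}z$. Hence $h-f_-(1/z)=(\op_\theta g_+)(1/z)+(\op_\theta g_+)(z)$. The other case is symmetric.
\end{proof}

On a plane wave, the defect in \eqref{eq:bc} at the $n$th primal vertex of $\partial_-$ is
\begin{equation}\label{eq:defect}
X_\omega(v,\alpha_-)-X_\omega(v,\beta_--\pi)=\big(E(w+\xi_-)E(w-\xi_-)\big)^nB_-(w),
\end{equation}
where
\[
B_\pm(w)=\nc(w+\tfrac\pi2-\eta_\pm)-\nc(w+\tfrac\pi2+\eta_\pm).
\]
On $\partial_+$ the defect is given by the same expression in $w'$, $\xi_+$ and $B_+$. The factor raised to the power $n$ is even in $w$. So we look for an amplitude $s$ that makes $B_-(w)s$ odd in $w$ and $B_+(w')s$ odd in $w'$.

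From here until the proof of Theorem \ref{thm:main} we allow $\theta$ and $\eta_\pm$ to vary as complex parameters, with $\re\theta>0$ and $\psi_-$ fixed. Write $(a;q)=\prod_{l\ge0}(1-aq^l)$ and $\vartheta_q(a)=(a;q)(q/a;q)$, and put
\[
y=e^{-\eps\pi/2},\quad q=y^4,\quad p=e^{-2\eps\theta},\quad\lambda_\pm=e^{\eps\eta_\pm},
\]
\[
R(\zeta)=\frac{(y^3\zeta;q)}{(y\zeta;q)},\qquad\rho_\pm(\zeta)=\frac{R(\zeta)R(\lambda_\pm\zeta)R(\zeta/\lambda_\pm)}{R(-\zeta)} .
\]
Comparing zeros, poles and periods gives
\begin{equation}\label{eq:RE}
\frac{R(\zeta)}{R(1/\zeta)}=\frac{\vartheta_q(y/\zeta)}{\vartheta_q(y\zeta)}=\mathrm{const}\cdot\zeta^{-1/2}E(\phi)\qquad\text{for }\zeta=ye^{\eps\phi}.
\end{equation}
The function $B_-$ is antiperiodic under $2\pi$ and under $i\tau$, and has poles at $\pi/2\pm\eta_-$. It vanishes at $-\pi/2$ because $\nc$ is even, and at $\pi/2+i\tau/2$ by \eqref{eq:Zval}. Therefore
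\[
B_-(w)=\mathrm{const}\cdot z^{1/2}\frac{\vartheta_q(y/z)\,\vartheta_q(-yz)}{\vartheta_q(y\lambda_-z)\,\vartheta_q(yz/\lambda_-)},\qquad\frac{B_-(w)}{B_-(-w)}=z\,\frac{\rho_-(z)}{\rho_-(1/z)} .
\]
Thus $B_-(w)z^{-1/2}\rho_-(1/z)$ is even in $w$, and the same holds for the other side.

For $\theta>0$ and $|\re\eta_\pm|<\pi/2$ we apply Lemma \ref{lem:op} to $f_\pm=\log\rho_\pm$. Expanding $(1-\op_{2\theta})^{-1}$ as a geometric series gives
\[
u=e^h=\prod_{j\ge0}\rho_-(p^j/z)\,\rho_-(p^{j+1}z)\,\rho_+(p^{j+1/2}/z)\,\rho_+(p^{j+1/2}z),
\]
a product that is meromorphic in all its variables. We define
\begin{equation}\label{eq:s}
s(\omega)=\frac{z^{-3/2}\,\vartheta_p(z^2)}{\vartheta_p(-yz)\,\vartheta_p(-y/z)}\;u(\omega).
\end{equation}

\begin{lemma}\label{lem:s}
The function $s$ is antiperiodic under $i\tau$ and even in each of $\eta_\pm$. The product $B_-(w)s$ is odd in $w$, and $B_+(w')s$ is odd in $w'$. Modulo $i\tau$, the poles of $s$ are among the following points, where $j,l\ge0$ and $\delta_\pm\in\{0,\eta_\pm,-\eta_\pm,-\pi+i\tau/2\}$:
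\[
\begin{array}{c|l|l}
&\text{left poles}&\text{right poles}\\\hline
\mathrm{(a)}&w=\frac\pi2-2j\theta+\frac{i\tau}2&w=-\frac\pi2+(2j+2)\theta+\frac{i\tau}2\\[2pt]
\mathrm{(b)}&w=-\frac\pi2-2\pi l-2j\theta+\delta_-&w=\frac\pi2+2\pi l+(2j+1)\theta-\delta_+\\[2pt]
\mathrm{(b)}&w=-\frac\pi2-2\pi l-(2j+1)\theta+\delta_+&w=\frac\pi2+2\pi l+(2j+2)\theta-\delta_-
\end{array}
\]
\end{lemma}

\begin{proof}
The first sentence is clear from the definitions. By Lemma \ref{lem:op}, $B_-(w)z^{-1/2}u$ is even in $w$ and $B_+(w')z'^{-1/2}u$ is even in $w'$. Put $O(z)=\vartheta_p(z^2)/(\vartheta_p(-yz)\vartheta_p(-y/z))$. The relations $\vartheta_p(pa)=\vartheta_p(1/a)=-\vartheta_p(a)/a$ show that $z^{-1}O(z)$ changes sign under $z\to1/z$, and that $z^{-2}O(z)$ changes sign under $z\to1/(pz)$. These two maps are $w\to-w$ and $w'\to-w'$. Since $zz'$ is constant, both oddness claims follow.

The poles (b) are those of $u$. The poles of $O$ lie at $w\in\pm\frac\pi2+\frac{i\tau}2+2\theta\Z$. Those not listed in (a) are cancelled by the zero of $\rho_-$ at $\zeta=-1/y$.
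\end{proof}

\subsection{An explicit solution}

The factors $E(\omega-\gamma)$, $\nc(\omega-\gamma)$ and $\dc(\omega-\gamma)$ have poles at $\gamma+\pi+2\pi l$. We call these \emph{right} poles for $l\ge0$ and \emph{left} poles for $l<0$. For a product $f$ of such factors that is antiperiodic under $i\tau$, put
\[
I[f]=\frac1{2\pi i\,r}\oint f(\omega)s(\omega)\,d\omega,\qquad r=\frac{i}{\dn(\pi-\eta_-)}\Res_{\omega=\omega_*}s(\omega).
\]
The contour goes once upwards around the cylinder $\C/i\tau\Z$, with the left poles of $f$ and $s$ on its left and the right poles on its right. Equivalently, one integrates over a vertical line, adds the residues at the left poles that lie to its right, and subtracts those at the right poles that lie to its left. Thus $I[f]$ is meromorphic in the parameters. It can be singular only where a left pole meets a right pole or where $r=0$.

The residues of $O$ are monomials in $y$ and $p$ divided by $(p;p)^2$. This has two consequences. First,
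\begin{equation}\label{eq:r}
r=\mathrm{const}\cdot\dn\eta_-\cdot u(\omega_*),
\end{equation}
where the constant is non-zero and independent of $\eta_\pm$. For real parameters $u(\omega_*)>0$, so $r\ne0$. Second, left and right poles of type (a) meet only when $\pi/\theta$ is an even integer, and both residues then have finite limits. For these $\theta$ we define $I$ by continuity.

\begin{lemma}\label{lem:vanish}
For every $n\ge0$ the functional $I$ vanishes on the right-hand side of \eqref{eq:defect}, and on its analogue for $\partial_+$.
\end{lemma}

\begin{proof}
By analytic continuation we may assume $\theta>\pi$ and $0<\eta_\pm<\pi/2$. The zero of $B_-$ cancels the pole at $\omega_*$, so the contour can be taken to be $\re w=0$. The integrand is odd in $w$ by Lemma \ref{lem:s}, and the integral vanishes. For $\partial_+$ use the line $\re w'=0$.
\end{proof}

For the parameters of the wedge we define $V(c)=I[X_\omega(c)]$, where $X_\omega(c)$ is factorized along the directions of $c$ as in the proof of Lemma \ref{lem:decay}.

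\begin{proposition}\label{prop:V}
$V$ is a free solution. If $\alpha_-$ is a direction of $c$, then $|V(c)-Z(c)|\le Ce^{-\kappa|c|}$. Otherwise $|V(c)|\le Ce^{-\kappa|c|}$.
\end{proposition}

\begin{proof}
By (G1) and (G3) one contour serves for the four links of a rhombus, so $V$ is a solution. It is free by Lemma \ref{lem:vanish}.

Integrate over the line $\re\omega=\varphi$, with $\varphi$ admissible for $c$ and chosen to avoid the poles of $s$. The poles of $X_\omega(c)$ lie on the correct sides of this line. So do the poles of type (b), since the left ones have $\re w\le0$ and the right ones have $\re w\ge\theta$. The line integral is exponentially small by Lemma \ref{lem:decay}(i).

Finitely many poles of type (a) contribute residues. Those other than $\omega_*$ are covered by Lemma \ref{lem:decay}(ii). The pole $\omega_*$ contributes exactly when $\varphi<\psi_-+\pi/2$, and by the choice of $r$ its contribution is $Z(c)$. This inequality always holds when $\alpha_-$ is a direction of $c$. In the other case Lemma \ref{lem:decay}(iii) finishes the proof.
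\end{proof}

\subsection{The values at the tip}

Let $a_\pm=I[\nc(\omega-\alpha_\pm)]$, where $\alpha_-=\psi_--\frac\pi2+\eta_-$ and $\alpha_+=\psi_++\frac\pi2-\eta_+$ now vary with the parameters. For the parameters of the wedge, $a_\pm=V(o,\alpha_\pm)$. Define
\[
N(\eta_-,\eta_+)=a_-+a_+,\qquad t(\phi)=\frac{\sn\phi}{1+\cn\phi}.
\]

\begin{lemma}\label{lem:sym}
The function $N$ is even and $2i\tau$-periodic in each variable, and
\begin{equation}\label{eq:exchange}
N(\theta-\eta_+,\theta-\eta_-)=\frac{N(\eta_-,\eta_+)}{t(\pi-\theta+\eta_-+\eta_+)} .
\end{equation}
\end{lemma}

\begin{proof}
Periodicity is clear. Both $s$ and $r$ are even in $\eta_\pm$, so evenness of $N$ is the case $n=0$ of Lemma \ref{lem:vanish}.

Mark with a tilde the objects belonging to $\tilde\eta_\pm=\theta-\eta_\mp$. Then $\tilde\alpha_-=\alpha_+-\pi$ and $\tilde\alpha_+=\alpha_-+\pi$. The product for $\tilde s/s=\tilde u/u$ telescopes, and \eqref{eq:RE} gives
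\[
\frac{\tilde s}{s}=\frac{R(z/\lambda_-)}{R(\lambda_-/z)}\,\frac{R(z'/\lambda_+)}{R(\lambda_+/z')}=\frac{\mathrm{const}}{E(\omega-\tilde\alpha_-)E(\omega-\tilde\alpha_+)} .
\]
At $\omega=\omega_*$ the last denominator equals $\dn(\pi-\eta_-)/\dn(\pi-\tilde\eta_-)$, by \eqref{eq:shift}. Hence the normalizations match:
\begin{equation}\label{eq:move}
s/r=E(\omega-\tilde\alpha_-)E(\omega-\tilde\alpha_+)\,\tilde s/\tilde r .
\end{equation}

By analytic continuation we may assume that $\theta>\pi$ and that $\eta_\pm$ are close to $\theta/2-\pi/4$. The line $\re w=\theta/2$ is then a valid contour for all four integrals $a_\pm,\tilde a_\pm$. Consider one rhombus with links of directions $\tilde\alpha_-$ and $\tilde\alpha_+$ at a primal vertex $v$. Its angle there is $\phi=\pi-\theta+\eta_-+\eta_+$. Superpose the plane waves based at $v$ with amplitude $\tilde s/\tilde r$. The resulting solution has the values $\tilde a_\pm$ at $v$. By \eqref{eq:move} its values at the opposite vertex are $X(v',\tilde\alpha_+-\pi)=a_-$ and $X(v',\tilde\alpha_--\pi)=-a_+$. Equation \eqref{eq:P} and its inverse give
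\[
\tilde a_-=\cn\phi\;\tilde a_++\sn\phi\;a_-,\qquad\tilde a_+=\cn\phi\;\tilde a_-+\sn\phi\;a_+ .
\]
Adding these yields $(1-\cn\phi)\tilde N=\sn\phi\;N$, which is \eqref{eq:exchange}.
\end{proof}

\begin{lemma}\label{lem:hol}
Let $\theta>0$ with $\pi/\theta$ not an even integer. The polar set of $N$ is a union of complex lines of the forms $\eta_\pm=\mathrm{const}$ and $\eta_-\pm\eta_+=\mathrm{const}$. The function $N$ is holomorphic near the tube $\mathcal T=\{0\le\re\eta_\pm\le\theta/2\}$, and $N(i\tau/2,\eta_+)=1$.
\end{lemma}

\begin{proof}
The form of the polar set follows from the list in Lemma \ref{lem:s} and from \eqref{eq:r}.

We first examine $r$ on $\mathcal T$. The factors of $u(\omega_*)$ that depend on $\eta_\pm$ are $R(-y\lambda_-)$, $R(-y/\lambda_-)$, and values of $R$ at points of modulus at most $p^{1/4}/y<1/y$. The latter are finite and non-zero. By \eqref{eq:RE} and \eqref{eq:shift}, $\dn\eta_-$ is a constant multiple of $\lambda_-^{1/2}\vartheta_q(-y^2\lambda_-)/\vartheta_q(-\lambda_-)$. Hence
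\[
\dn\eta_-\cdot R(-y\lambda_-)R(-y/\lambda_-)=\frac{\mathrm{const}}{\cosh(\eps\eta_-/2)} .
\]
So near $\mathcal T$ the function $1/r$ is $\cosh(\eps\eta_-/2)$ times a holomorphic function.

Next we look for collisions of poles in $\mathcal T$, leaving aside the left poles of type (a) for the moment. In the integral $a_-$ the other left poles have $\re w\le\re\eta_--\frac\pi2$, and the right poles have
\[
\re w\ge\min\big(2\theta-\tfrac\pi2,\ \re\eta_-+\tfrac\pi2,\ \theta+\tfrac\pi2-\re\eta_+\big).
\]
In the integral $a_+$ the other left poles have $\re w\le\theta-\frac\pi2-\re\eta_+$, and the right poles have
\[
\re w\ge\min\big(2\theta-\tfrac\pi2,\ \theta+\tfrac\pi2-\re\eta_+\big).
\]
In both cases there is no collision.

The left poles of type (a) have $\re w\le\pi/2$, and by assumption they avoid the right poles of type (a). All other right poles have $\re w\ge\pi/2$. The only possible collision is thus between $\omega_*$ and the pole $\alpha_-+\pi$ in the integral $a_-$, at $\eta_-\in i\tau/2+i\tau\Z$.

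Near such a point, move the contour of $a_-$ across $\omega_*$. By \eqref{eq:Zval} we obtain
\[
N=k\cd\eta_-+\frac1r\cdot(\text{a holomorphic function}).
\]
Both terms are holomorphic there. At $\eta_-=i\tau/2$ the first equals $1$ and the second vanishes.
\end{proof}

\begin{proposition}\label{prop:N}
With $F$ as in \eqref{eq:F}, we have $N(\eta_-,\eta_+)\,F(\eta_-+\eta_+)\,F(\eta_--\eta_+)=1$.
\end{proposition}

\begin{proof}
The product \eqref{eq:F} is meromorphic and even. Expanding its logarithm gives, for $|\re x|<\theta+\pi$,
\begin{equation}\label{eq:logF}
\log F(x)=-\sum_{n\text{ odd}}\frac1n\,\frac{\cosh(n\eps x/2)}{\sinh(n\eps\theta/2)\cosh(n\eps\pi/2)} .
\end{equation}
In particular $F$ has no zeros or poles in this strip, and $F(x+i\tau)=1/F(x)$. Comparing \eqref{eq:logF} term by term with \eqref{eq:logt} gives $F(\theta-x)=t(\pi+x)F(\theta+x)$.

Let $G(\eta_-,\eta_+)$ be the product in the statement, and assume first that $\pi/\theta$ is not an even integer. By Lemma \ref{lem:sym}, $G$ is $2i\tau$-periodic in each variable and invariant under the three reflections
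\[
\eta_-\to-\eta_-,\qquad\eta_+\to-\eta_+,\qquad(\eta_-,\eta_+)\to(\theta-\eta_+,\theta-\eta_-).
\]
Its polar set is a union of lines of the forms in Lemma \ref{lem:hol}. The reflections carry any such line either to a line $\eta_\pm=c$ with $0\le\re c\le\theta/2$, or to a line $\eta_-+\eta_+=c$ with $0\le\re c\le\theta$. Each of these meets $\mathcal T$, where $G$ is holomorphic. So $G$ is entire.

The reflections also generate the translations by $2\theta$ in each variable. Thus $G$ is doubly periodic in each variable, and hence constant. At $\eta_-=i\tau/2$ we have $N=1$ and $F(\eta_++i\tau/2)F(\eta_+-i\tau/2)=1$, so $G=1$. The excluded values of $\theta$ follow by continuity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Both $U$ and $V$ are free solutions, so $H=H_{U,V}$ takes constant values $H_\pm$ on the dual vertices of $\partial_\pm$. Evaluating $H(o)$ through the two boundary links at the tip gives $H_-+ma_-=H_+-ma_+$. That is,
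\[
H_+-H_-=mN .
\]

We compute the same difference along a distant path. Start on $\partial_-$ and follow $\Gamma+j\mathsf t$ for $j$ steps. Then go around to $\partial_+$ in $O(j)$ further steps, staying at distance at least $\kappa j$ from $\partial_-$.

On the second part of the path $U$ is bounded and $V=O(e^{-\kappa j})$, by Proposition \ref{prop:V} and Lemma \ref{lem:decay}(iii). This part contributes nothing in the limit $j\to\infty$. On the first part $V=Z+O(e^{-\kappa j})$, the values of $Z$ decay exponentially along $\Gamma$, and $U$ converges boundedly to $Z$ by Proposition \ref{prop:U}. Hence $H_+-H_-=\Phi(Z,Z)=1$.

So $m=1/N$, and Proposition \ref{prop:N} gives $m=F(\eta_-+\eta_+)F(\eta_--\eta_+)$. Since $\eta_-+\eta_+\le\pi<\theta+\pi$, the series \eqref{eq:logF} applies to both factors. Their sum is the exponent in \eqref{eq:main}. \qed

\section{Critical behaviour}

\begin{corollary}\label{cor:crit}
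Fix the graph $\Omega$ and the ratios of the couplings, and let $T\uparrow T_c$. Let $\theta_c$ and $\eta_\pm$ denote the limiting angles. Then
\[
m\sim\mathcal A\,\Big(\frac k4\Big)^{\pi/\theta_c},\qquad\log\mathcal A=-\int_0^\infty\Big(\frac{\cosh(\eta_-x)\cosh(\eta_+x)}{\sinh(\theta_cx)\cosh(\pi x)}-\frac1{\theta_cx}\Big)\frac{dx}x .
\]
Moreover $k^2$ is asymptotic to a positive multiple of $T_c-T$. The corner exponent is therefore $\pi/(2\theta_c)$.
\end{corollary}

\begin{proof}
As $k\to0$ we have $\eps\to0$ and $e^{-\pi/\eps}\sim k^2/16$. Write the $n$th term of the sum in \eqref{eq:main} as $\eps\,g(x)/x$, where $x=n\eps/2$ and $g(x)=\cosh(\eta_-x)\cosh(\eta_+x)/(\sinh(\theta x)\cosh(\pi x))$. The part $1/(\theta x)$ of $g$ contributes
\[
\frac4{\eps\theta}\sum_{n\text{ odd}}\frac1{n^2}=\frac{\pi^2}{2\eps\theta}.
\]
The remainder is a Riemann sum of mesh $\eps$ for $(g(x)-1/(\theta x))/x$. This function is continuous on $[0,\infty)$ and is $O(x^{-2})$, locally uniformly in the angles. The sum therefore converges to $-\log\mathcal A$.

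By Appendix \ref{sec:app}, $k^2$ has a simple zero at $T_c$ and $\theta=\theta_c+O(k^2)$. Hence $e^{-\pi^2/(2\eps\theta)}\sim(k/4)^{\pi/\theta_c}$.
\end{proof}

\section{Algebraicity}

\begin{corollary}\label{cor:alg}
On the isotropic square lattice, the corner magnetization of a wedge made of $M$ quadrants is an algebraic function of $e^{-2J}$ if and only if $4\nmid M$.
\end{corollary}

\begin{proof}
Formula \eqref{eq:iso} defines $m$ as an analytic function of $b$ for $|b|<1$. Here $b^4$ is the nome of the modulus $k'=1/\sinh^22J$, so $k'$ is a modular function.

Suppose that $4\nmid M$. The poles of $P_M$ are then simple and lie at $L$th roots of unity, with $L=8M$. Also $P_M(0)=P_M(\infty)=0$ and $P_M(1/b)=-P_M(b)$. Hence $P_M=\sum_{j\ge1}c_jb^j$, where the integers $c_j$ are $L$-periodic, $c_L=0$ and $c_{L-j}=c_j$. It follows that
\[
m^2=\prod_{j\ge1}\Big(\frac{1-b^j}{1+b^j}\Big)^{2c_j}=\prod_{j=1}^{L-1}\Big(\frac{\vartheta_{b^L}(b^j)}{\vartheta_{b^L}(-b^j)}\Big)^{c_j}.
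\]
Up to a constant, each factor is a quotient of two Siegel functions, and hence a modular function for a congruence subgroup \cite[Chapter 2]{KL}. Any two such functions are algebraically dependent. So $m$ is algebraic in $k'$, and therefore in $e^{-2J}$.

Now suppose that $4\mid M$. Put $\zeta=e^{i\pi/4}$ and $b=\zeta e^{-\delta}$, and let $\delta\to0$ along a ray in the open right half-plane. For odd $n$ we have $|P_M(b^n)|\le C/|n\delta|^2$, so dominated convergence gives
\[
\delta^2\log m\longrightarrow-\frac1{4M}\sum_{n\text{ odd}}\frac{\zeta^{(M+1)n}(1+\zeta^n)^2}{n^3} .
\]
The first term of the sum has modulus $2+\sqrt2$, and the others add up to less than $1$ in modulus. So the limit is non-zero, and along a suitable ray $|m|\ge\exp(\kappa/|\delta|^2)$.

On the other hand, $b$ approaches a cusp along this ray. There $k'^2$ tends to $0$, $1$ or $\infty$ at a rate $\exp(\pm\mathrm{const}/|\delta|)$. An algebraic function of $k'$ is thus at most $\exp(C/|\delta|)$, and $m$ cannot be one.
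\end{proof}

\appendix
\section{Elliptic functions}\label{sec:app}

We collect the formulas used above; see \cite[Chapter 16]{AS}. As usual $k'=\sqrt{1-k^2}$, $K=K(k)$ and $K'=K(k')$. We write $\scj=\sn/\cn$, $\nc=1/\cn$, and so on. With our scaling of the argument, the angles $\pi$ and $i\tau/2$ correspond to $K$ and $iK'$.

Under $\phi\to\phi+2\pi$ the functions $\sn$ and $\cn$ change sign, and under $\phi\to\phi+i\tau$ the functions $\cn$ and $\dn$ do. The smaller shifts give
\begin{equation}\label{eq:shift}
\begin{gathered}
\sn(\pi\pm\phi)=\cd\phi,\qquad\cn(\phi+\pi)=-k'\sd\phi,\qquad\dn(\pi\pm\phi)=k'/\dn\phi,\\
E(\phi+\tfrac{i\tau}2)=-\sqrt{k'}/\dn\phi,\qquad\nc(\phi+\tfrac{i\tau}2)=ik\sd\phi,\qquad k\cd(\tfrac{i\tau}2)=1 .
\end{gathered}
\end{equation}
From $E(\phi)E(\phi+\pi)=1$ and the reality of $\scj$ we get $|E|=1$ on the lines $\re\phi=\pm\pi/2$. The maximum principle then gives $|E|<1$ between them. The addition formula that we need is
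\begin{equation}\label{eq:add}
\cn y=\cn x\,\cn(x-y)+\sn x\,\sn(x-y)\,\dn y .
\end{equation}

The derivative of $\log t(\pi+x)$ is $(K/\pi)\,k'\nc x$, and $t(\pi)=1$. Jacobi's imaginary transformation and the Fourier series of $\cn$ therefore give, for $|\re x|<\pi$,
\begin{equation}\label{eq:logt}
\log t(\pi+x)=\sum_{n\text{ odd}}\frac2n\,\frac{\sinh(n\eps x/2)}{\cosh(n\eps\pi/2)} .
\end{equation}

Finally we justify \eqref{eq:param}. Put $x_i=\arctan\sinh2J_i$. The first equation says that
\[
\phi_i=\frac\pi{K}\int_0^{x_i}\frac{dx}{\sqrt{1-k^2\sin^2x}} .
\]
As $k$ increases, the normalized density moves towards $\pi/2$. So $\phi_i$ decreases strictly from $2x_i$ to $0$ as $k$ goes from $0$ to $1$. Hence $\sum\phi_i=\pi$ has exactly one solution $k\in(0,1)$ when $\sum x_i>\pi/2$. Near $k=0$ we have $\phi_i=2x_i-\frac14k^2\sin2x_i+O(k^4)$. By the implicit function theorem, $k^2$ and the $\phi_i$ are analytic in $T$ near $T_c$, and $k^2$ has a simple zero there. On the square lattice, $k'=1/(\sinh2J_1\sinh2J_2)$.

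\end{document}
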